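\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{sp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\codim}{codim}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\gl}{\mathfrak{gl}}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}
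\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cY{\mathcal Y}
\def\AA{\mathbb A}\def\CC{\mathbb C}\def\GG{\mathbb G}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\PGL{\mathrm{PGL}}

\title[Motivic mirror symmetry in all ranks, degrees and characteristics]{Motivic mirror symmetry for Higgs bundles in all ranks, degrees and characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hoskins and Pepin Lehalleur proved that the motive of the $\SL_n$-Higgs moduli space of a curve is the twisted orbifold motive of the $\PGL_n$-Higgs moduli space, provided that $n$ is invertible in the ground field and coprime to the degree. We remove both hypotheses, and we show that the isomorphism already holds over the Hitchin base. When the characteristic divides $n$, the twisted sectors are indexed by homomorphisms from $\mu_n$ to the Jacobian. When the degree is not coprime to $n$, the constant motive is replaced by a motivic lift of the BPS sheaf, which we construct in every characteristic. The proof rests on a nilpotence theorem for relative correspondences on abelian fibrations with singular fibres, and on a specialisation from parabolic Higgs bundles with generic residues.
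\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix an algebraically closed field $k$ and a smooth projective connected curve $C/k$ of genus $g\geq 2$, with Jacobian $J$. The moduli space $\cM$ of semistable Higgs bundles $(E,\theta\colon E\to E\otimes K_C)$ of rank $n$ and degree $d$ has a proper Hitchin map to $\cA=\bigoplus_{i=1}^nH^0(C,K_C^i)$. For $L\in\Pic^d(C)$, the conditions $\det E\simeq L$ and $\tr\theta=0$ cut out the $\SL_n$-Higgs moduli space
\[ h_L\colon\cM_L\longrightarrow\cA_L=\bigoplus_{i=2}^nH^0(C,K_C^i).\]
The finite group scheme $\Gamma=J[n]$ acts on $\cM_L$ by tensor product, and the mirror partner of $\cM_L$ is the $\PGL_n$-Higgs moduli stack $\overline{\cM}=[\cM_L/\Gamma]$.

\subsection{Mirror symmetry for $\SL$ and $\PGL$-Higgs bundles}

Suppose that $n$ and $d$ are coprime. Hausel and Thaddeus \cite{HT} conjectured that, over $\CC$, the Hodge numbers of $\cM_L$ are the stringy Hodge numbers of $\overline{\cM}$ twisted by a gerbe $\delta_L$. This was proved by Groechenig, Wyss and Ziegler \cite{GWZ}, refined to an identity of virtual motives by Loeser and Wyss \cite{LW}, and refined to an isomorphism of Hodge modules on $\cA_L$ by Maulik and Shen \cite{MS}. For $n$ invertible in $k$, Hoskins and Pepin Lehalleur \cite[Theorem 1.1]{HPL} obtained an isomorphism of Voevodsky motives with coefficients in $\Lambda=\QQ(\zeta_n)$,
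\begin{equation}\label{eq HPL}
M(\cM_L)\simeq M_{\mathrm{orb}}(\overline{\cM},\delta_L):=\bigoplus_{\gamma}M(\cM_\gamma)_{\kappa(\gamma)}\{d_\gamma\}.
\end{equation}
Here $\gamma$ runs through $\Gamma$, the scheme $\cM_\gamma\subset\cM_L$ is its fixed locus, $\kappa(\gamma)$ is the character given by the Weil pairing, and $\{j\}=(j)[2j]$. They expected \eqref{eq HPL} to come from an isomorphism of motives over $\cA_L$.

If the characteristic $p$ divides $n$, then $\Gamma$ is not reduced, $\cM_L$ need not be smooth, and the Weil pairing is trivial on the $p$-primary part of $\Gamma(k)$. The motive of $\cM_L$ is then in general not the specialisation of its counterpart in characteristic zero (Example \ref{ex rank two}). Following the definition of the cyclotomic inertia stack \cite{AGV}, we index the twisted sectors by
\[\Gamma_\mu:=\Hom(\mu_n,\Gamma)\simeq H^1_{\text{\'et}}(C,\ZZ/n\ZZ).\]
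If $n$ is invertible in $k$, a primitive $n$th root of unity identifies $\Gamma_\mu$ with $\Gamma$. In any characteristic, an element $\gamma\in\Gamma_\mu$ determines a connected cyclic \'etale cover $\pi\colon C'\to C$ of degree $m\mid n$, a faithful character $\chi$ of its Galois group $G$, and a character $\kappa(\gamma)$ of $\Gamma(k)$; see \S\ref{sec covers}. We put
\[ r=n/m,\qquad d_\gamma=n(n-r)(g-1),\]
and write $h_\gamma\colon\cM_\gamma\to\cA_L$ for the restriction of $h_L$ to the fixed locus of $\gamma\colon\mu_n\to\Gamma$.

\subsection{Results and methods}

Our first result removes the hypothesis on the characteristic and holds over the Hitchin base.

\begin{thm}[Motivic mirror symmetry]\label{main coprime}
Let $k$ have any characteristic, possibly dividing $n$, and let $d$ be coprime to $n$. For every $\gamma\in\Gamma_\mu$ there is an isomorphism in $\DM(\cA_L,\Lambda)$
\[(h_{L*}\one)_{\kappa(\gamma)}\simeq(h_{\gamma*}\one)_{\kappa(\gamma)}\{-d_\gamma\}.\]
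Consequently \eqref{eq HPL} holds in $\DM(k,\Lambda)$, with the sum taken over $\Gamma_\mu$.
\end{thm}

In non-coprime degree, the expected replacement for cohomology is BPS cohomology \cite{KK,MS2,BDIKP}. In \S\ref{sec BPS} we construct a \emph{BPS motive} $\cB\in\DM(\cM,\Lambda)$ for all $n$, $d$ and $k$. It is the unit motive when $n$ and $d$ are coprime, and over $\CC$ it realises to the BPS sheaf up to a shift.

Let $L'$ be a second line bundle on $C$, of degree $e$. Let $\cM'$ be the moduli space of semistable Higgs bundles of rank $r$ and degree $e$ on $C'$, with BPS motive $\cB'$. The conditions $\det\pi_*E'\simeq L'$ and $\tr\pi_*\theta'=0$ define a subscheme $\cM_\pi\subset\cM'$ with an action of $G\times\Gamma$. The characteristic polynomial of $\pi_*\theta'$ gives an invariant map $h_\pi\colon\cM_\pi\to\cA_L$. We keep the names $\cB$ and $\cB'$ for the restrictions to $\cM_L$ and $\cM_\pi$.

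\begin{thm}[Motivic mirror symmetry in all degrees]\label{main}
Let the characteristic of $k$, the rank $n$ and the degrees $d$ and $e$ be arbitrary. For every $\gamma\in\Gamma_\mu$ there is an isomorphism in $\DM(\cA_L,\Lambda)$
\[(h_{L*}\cB)_{\kappa(\gamma)}\simeq\big((h_{\pi*}\cB')^{\Gamma(k)}\big)_{\chi^{-d}}\{-d_\gamma\}.\]
The sum of the left-hand sides over all $\gamma\in\Gamma_\mu$ is $h_{L*}\cB$.
\end{thm}

The right-hand side is the $\gamma$-sector for $\PGL_n$-Higgs bundles of degree $e$, with $\chi^{-d}$ playing the role of the gerbe. If $e$ is coprime to $n$ and $et\equiv d \bmod n$, then Lemmas \ref{lemma shift} and \ref{lemma fixed} rewrite it using the $\kappa(\gamma)^t$-part of the fixed locus in $\cM_{L'}$. This is the two-degree form of the Hausel--Thaddeus conjecture in \cite[Theorem 0.5]{MS}. We also deduce the motivic $\chi$-independence for $\SL_n$ expected in \cite{HPL} (Corollary \ref{cor chi}).

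The proof has three steps. In \S\ref{sec nil} we show that on a $\delta$-regular abelian fibration, in the sense of Ng\^o, every homologically trivial relative self-correspondence is nilpotent (Theorem \ref{thm nil}). This takes the place of the conservativity theorem for abelian motives used in \cite{HPL}, and it requires no knowledge of the motives of the fibres. In \S\ref{sec elliptic} we use it to lift the endoscopic decomposition to Chow motives, for twisted Higgs bundles over $\CC$ with integral spectral curve. In \S\S\ref{sec BPS}--\ref{sec proof} we specialise from parabolic Higgs bundles with generic residues in characteristic zero to those with nilpotent residues over $k$, and take the sign part for the Weyl group. During the specialisation the determinant and the trace vary, as coordinates on the base. All total spaces therefore remain smooth, and the singular space $\cM_L$ appears only at the end, by base change.

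\subsection{Related works and further directions}

Our cohomological input is due to Ng\^o \cite{Ngo}, Yun \cite{Yun} and Maulik--Shen \cite{MS,MS2}. The paper \cite{MS2} proves mirror symmetry in arbitrary degree for the intersection cohomology of Higgs bundles twisted by a divisor of even degree $>2g-2$. Maneval \cite{Maneval} studies arbitrary degrees by $p$-adic integration. Over the elliptic locus, Larsen \cite{Larsen} compares the two sides by a Fourier--Mukai transform, and obtains an isomorphism of Hodge structures up to Tate twists.

The degeneration from generic residues, followed by Springer theory, was used by Hausel, Mellit, Minets and Schiffmann \cite{HMMS}. Maulik, Shen and Yin \cite{MSY} applied it to algebraic cycles, and proved relative motivic $\chi$-independence for $\GL_n$ in coprime degree over $\CC$. We follow their strategy in \S\ref{sec BPS}. Our definition of $\cB$ as a sign part is modelled on the description of Kac polynomials by Hausel, Letellier and Rodriguez-Villegas \cite{HLV}.

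The nilpotence argument and the sign projector both need rational coefficients, so we obtain no integral statement. We also do not treat the intersection motive of $\cM_L$ in non-coprime degree.

\subsection*{Motivic set-up}

All motives and Chow groups have coefficients in $\Lambda=\QQ(\zeta_n)$. We use the six operations on $\DM(-,\Lambda)$, its invariance under universal homeomorphisms, and descent along quotients by finite groups \cite{CD}. For $f\colon X\to B$, put $\fh(X/B)=f_*\one$. If $X$ and $Y$ are smooth, quasi-projective and of pure dimension over $k$, and proper over a quasi-projective scheme $B$, then
\begin{equation}\label{eq corr}
\Hom\big(\fh(X/B),\fh(Y/B)\{j\}\big)=\CH_{\dim Y-j}(X\times_BY),
\end{equation}
and composition is that of relative correspondences \cite{CH,Jin}. In particular, a morphism between such motives over an open subset of $B$ extends to $B$.

If a finite group acts on a motive $M$ by pullback and $\psi$ is a character, then $M_\psi$ denotes the $\psi$-isotypical summand. Several subscripts refer to commuting actions.

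\section{Cyclic covers and fixed loci in arbitrary characteristic}\label{sec covers}

\subsection{Characters}

View $\gamma\in\Gamma_\mu$ as a homomorphism $\pi_1(C)\to\ZZ/n\ZZ$. Its kernel defines $\pi\colon C'\to C$, and $\chi=\zeta_n^\gamma$. Since $\pi_1(C)^{\mathrm{ab}}=\pi_1(J)$, the cover $\pi$ is pulled back from an \'etale isogeny $J_\gamma\to J$ with kernel $G$. Multiplication by $n$ and the norm lift uniquely to homomorphisms
\[\rho\colon J\to J_\gamma,\qquad\widetilde{\Nm}\colon\Pic^0(C')\to J_\gamma.\]
The first sends $\Gamma$ to $G$, and we set $\kappa=\kappa(\gamma)=\chi\circ\rho|_{\Gamma(k)}$. In every characteristic $\pi_1(J)/n=\Gamma(k)$. Hence $\gamma\mapsto\kappa(\gamma)$ is an isomorphism from $\Gamma_\mu$ to the character group of $\Gamma(k)$.

For $N\in\Pic(C)$, let $(\sigma,\tau)\in G\times\Gamma(k)$ act on $\Nm^{-1}(N)\subset\Pic(C')$ by $\xi\mapsto\sigma_*\xi\otimes\pi^*\tau^{r}$.

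\begin{lemma}\label{lemma shift}
Let $X$ be a $G\times\Gamma(k)$-scheme with an equivariant map to $\Nm^{-1}(N)$ and an invariant map $f\colon X\to B$. For an equivariant motive $F$ on $X$ and a character $\psi$ of $G$, we have
\[(f_*F)_{\psi,1}\simeq(f_*F)_{\psi\chi^{\deg N},\kappa}.\]
\end{lemma}
\begin{proof}
Choose $\xi_0\in\Nm^{-1}(N)$. The function $c(\xi)=\widetilde{\Nm}(\xi\otimes\xi_0^{-1})$ takes values in $G$, so it is locally constant. We have $\widetilde{\Nm}(\cO(\sigma y-y))=\sigma$ for $y\in C'$. We also have $\widetilde{\Nm}\circ r\pi^*=\rho$, since both sides lift multiplication by $n$. Thus $(\sigma,\tau)^*(\chi\circ c)=\chi(\sigma)^{\deg N}\kappa(\tau)\,(\chi\circ c)$, and multiplication by $\chi\circ c$ is the required isomorphism.
\end{proof}

The lemma applies to $\cM_\pi$ through $E'\mapsto\det E'$, with $\deg N=e$.

\subsection{Fixed loci}

In characteristic zero, the following description goes back to Narasimhan and Ramanan \cite{NR}; see also \cite[\S7]{HT}.

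\begin{lemma}\label{lemma fixed}
If $d$ is coprime to $n$ and $L'=L$, then $\pi_*$ induces a $\Gamma(k)$-equivariant universal homeomorphism $\cM_\pi/G\to\cM_\gamma$.
\end{lemma}
\begin{proof}
We omit Higgs fields from the notation; all morphisms preserve them. The image of $\gamma$ is the Cartier dual $\Spec k[G]$. It is embedded in $J$ by $\pi_*\cO_{C'}$, viewed as an invertible $\cO_C[G]$-module. So a stable Higgs bundle $E$ is fixed by $\gamma$ exactly when there is a $k[G]$-linear isomorphism $E\otimes\pi_*\cO_{C'}\simeq E\otimes_kk[G]$.

Let $E'\in\cM_\pi(k)$; it is stable because $r$ and $d$ are coprime. The formula $\pi^*\pi_*E'=\bigoplus_\sigma\sigma^*E'$ shows that $\pi_*E'$ is semistable, hence stable, and determines $E'$ up to $G$. It is fixed by $\gamma$, by the projection formula and $\pi^*\pi_*\cO_{C'}\simeq\cO_{C'}[G]$.

Conversely, let $E$ be fixed. Then $\End(\pi^*E)=\Hom(E,E\otimes\pi_*\cO_{C'})$ has dimension $m$. The maximal destabilising subobject and the socle of $\pi^*E$ descend to $C$, so $\pi^*E$ is polystable and $\End(\pi^*E)$ is a product of matrix algebras. Its $G$-invariants are $\End(E)=k$. Hence $G$ permutes the factors transitively, and the stabiliser of a factor fixes only the scalars in it. This stabiliser is cyclic, and an automorphism of a matrix algebra of size $>1$ is inner and so fixes a non-scalar matrix. Therefore $\End(\pi^*E)=k^m$, with $G$ permuting the factors simply transitively. By descent, $E\simeq\pi_*E'$ for a stable summand $E'$ of $\pi^*E$.

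The map $\cM_\pi/G\to\cM_\gamma$ is thus bijective on $k$-points. The map $q$ between Hitchin bases induced by $\pi_*$ is finite, as it is $\GG_m$-equivariant and $q^{-1}(0)=\{0\}$. So both schemes are proper over $\cA_L$, and the lemma follows.
\end{proof}

\section{A nilpotence theorem for abelian fibrations}\label{sec nil}

\begin{thm}\label{thm nil}
Let $f\colon X\to B$ be a proper morphism of quasi-projective complex varieties, with $X$ smooth of pure dimension. Let $P\to B$ be a smooth quasi-projective commutative group scheme with connected fibres, acting on $X$ with affine stabilisers. Write $a_b$ for the dimension of the maximal abelian quotient of $P_b$, and assume that
\begin{equation}\label{eq delta}
2\dim X_b-a_b\leq\dim X-\dim\overline{\{b\}}
\end{equation}
for every scheme-theoretic point $b\in f(X)$. Then:
\begin{enumerate}
\item an endomorphism of $\fh(X/B)$ with zero Betti realisation is nilpotent;
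\item an endomorphism of a direct summand of $\fh(X/B)$ with invertible Betti realisation is invertible.
\end{enumerate}
\end{thm}

When $X$ and $P$ are flat of the same relative dimension over $B$, the inequality \eqref{eq delta} says that the codimension of $b$ is at least the dimension of the affine part of $P_b$. This is Ng\^o's $\delta$-regularity. As in his support theorem \cite[\S7]{Ngo}, the abelian part of $P_b$ is used to improve a dimension count.

\subsection{Invariant correspondences over a field}

We work over an algebraically closed field of characteristic zero and use two known results.
\begin{itemize}
\item[(N1)] An algebraically trivial self-correspondence of a smooth projective variety is nilpotent \cite{Voevodsky,Voisin}.
\item[(N2)] Let $V$ be a Kimura finite-dimensional object of a rigid $\Lambda$-linear tensor category with $\End(\one)=\Lambda$. The ideal of those $w\in\End(V)$ with $\tr(ww')=0$ for all $w'$ is nilpotent, with exponent bounded in terms of the Kimura dimension of $V$ \cite[Proposition 9.1.14]{AK}. Motives of abelian varieties are finite-dimensional \cite{Kimura}.
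\end{itemize}

Let $P$ be a connected commutative algebraic group, $R$ its maximal connected affine subgroup, and $A=P/R$, of dimension $a$. Let $Z$ be a smooth projective $R$-variety, not necessarily connected, and put $Y=P\times^RZ$. This is a smooth $P$-variety fibred over $A$. It is projective because $Z$ has an $R$-linearised ample line bundle. Call $\phi\in\CH(Y\times Y)$ \emph{invariant} if its pullbacks to $P\times Y\times Y$ by the diagonal action and by the projection agree.

\begin{prop}\label{prop field}
Let $\phi,v\in\CH(Y\times Y)$. Suppose that $\phi$ is invariant, and that $v$ is numerically trivial and has no component of codimension $>a$. Then $\phi\circ v$ is nilpotent.
\end{prop}
\begin{proof}
By (N1), we may work with the Chow ring $\mathrm A(-)$ modulo algebraic equivalence.

\emph{Step 1: replacing $Y$ by $Y_0=A\times Z$.} The variety $Q=P\times Z$ is an $R$-torsor over both $Y$ and $Y_0$, and both torsors are pulled back from $P\to A$. The group $R$ is a product of copies of $\GG_m$ and $\GG_a$. So for every smooth $S$, the pullback $\CH(Y\times S)\to\CH(Q\times S)$ is surjective, with kernel generated by the first Chern classes of the line bundles attached to characters of $R$. These line bundles come from $\Pic^0(A)$. The same holds for $Y_0$. Surjectivity for all $S$ also shows that algebraic equivalences lift, so we obtain graded ring isomorphisms
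\[\mathrm A(Y\times S)\simeq\mathrm A(Q\times S)\simeq\mathrm A(Y_0\times S).\]

For projective $S$ they commute with the action of correspondences on $S$. By Yoneda's lemma they come from an isomorphism between the motives of $Y$ and $Y_0$ modulo algebraic equivalence. Pushforward to $S$ is induced by the degree morphism of these motives. That morphism is a cycle of codimension zero, so it is determined by its value on one point of each component. Each component of $Z$ has an $R$-fixed point $z$, by Borel's theorem, and $R\times\{z\}$ is a fibre of both $Q\to Y$ and $Q\to Y_0$. Hence our isomorphisms commute with pushforward to $S$.

Applying this to one factor at a time, we get an isomorphism $\mathrm A(Y\times Y)\simeq\mathrm A(Y_0\times Y_0)$ which respects codimension, composition and numerical triviality. We use it to transport $\phi$ and $v$.

\emph{Step 2: the shape of $\phi$.} Pull back the invariance of $\phi$ along
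\[Q\times Q\to P\times Y\times Y,\qquad(x,z,x',z')\mapsto(x,[0,z],[x'-x,z']).\]
It shows that, on $Q\times Q$, the class $\phi$ is pulled back from $P\times Z\times Z$ by $(x'-x,z,z')$. Put $\Xi=A\times Z\times Z$. Since $\mathrm A(P\times Z\times Z)=\mathrm A(\Xi)$, there is $\psi\in\mathrm A(\Xi)$ with
\[\phi(x,z,x',z')=\psi(x'-x,z,z')\quad\text{on }Y_0\times Y_0.\]
Here and below, pullbacks are written as substitutions of variables.

\emph{Step 3: composing along $A$ first.} The class $(\phi\circ v)^N$ is the pushforward of
\[\prod_{i=1}^Nv(x_i,z_i,x_i',z_i')\,\psi(x_{i+1}-x_i',z_i',z_{i+1})\]
to the coordinates $(x_1,z_1,x_{N+1},z_{N+1})$. Replace the coordinate $x_i'$ by $t_i=x_{i+1}-x_i'$. The factors $\psi$ then involve none of the $x_i$. Choose a representative of $v$ in $\CH(Y_0\times Y_0)$, and define a family of self-correspondences of $A$ parametrised by $\Xi$ by
\[w(x,y;t,z,z')=v(x,z,y-t,z').\]
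Let $w_i$ be its pullback by the $i$th projection $\Xi^N\to\Xi$. Pushing forward first along $x_2,\dots,x_N$, we see that it suffices to prove
\begin{equation}\label{eq product}
w_N\circ\dots\circ w_1=0\quad\text{for }N\gg0,
\end{equation}
where the composition is relative to $\Xi^N$.

Write $w=w'+w''$, with $w'$ of codimension $a$ and $w''$ of codimension $<a$, and expand \eqref{eq product}. A monomial with more than $a$ factors $w_i''$ has negative codimension, so it vanishes. Every other monomial contains at least $(N-a)/(a+1)$ consecutive factors $w'_i$.

Over a connected component of $\Xi^N$, the Chow motives of smooth projective families \cite{DeMu} form a rigid tensor category with $\End(\one)=\Lambda$. The constant motive of $A$ is finite-dimensional there, of Kimura dimension $2^{2a}$. Traces can be computed on a single fibre, on which $w_i'$ is numerically trivial. So all the $w_i'$ lie in the ideal of (N2), whose exponent is bounded independently of $N$. This proves \eqref{eq product}.
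\end{proof}

\subsection{Proof of Theorem \ref{thm nil}}

We suppress Tate twists. Let $u\in\CH_{\dim X}(X\times_BX)$ have zero realisation. Choose a maximal open subset $B^\circ\subset B$ over which a power of $u$ vanishes, and replace $u$ by that power. Suppose that $B\setminus B^\circ$ has a generic point $b$; necessarily $b\in f(X)$. We may replace $B$ by an open subset $B^\circ\cup S$, where $S$ is an arbitrarily small smooth dense open subset of $\overline{\{b\}}$. It suffices to show that $u$ is nilpotent over such a base, as this contradicts maximality.

Let $R$ be the affine part of the geometric fibre $P_{\bar b}$. Let $X_1$ be an irreducible component of $X_{\bar b}$, and let $o$ be the maximal dimension of an orbit in it. By Rosenlicht's theorem on generic quotients, there is a subvariety $V\subset X_1$ of dimension $\dim X_1-o$ with $P_{\bar b}V$ dense in $X_1$. The identity components of the stabilisers lie in $R$, so $R$-orbits in $X_1$ have dimension at most $o-a_b$. Therefore $\dim\overline{RV}\leq\dim X_1-a_b$. Let $Z$ be the disjoint union, over all $X_1$, of $R$-equivariant projective resolutions of the varieties $\overline{RV}$. Then $Y=P_{\bar b}\times^RZ$ maps equivariantly onto $X_{\bar b}$, and $\dim Y\leq\dim X_b$.

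After adding Galois conjugates to $Z$ and shrinking $S$, this map spreads out to an equivariant surjection $j\colon\cY\to X_S$, with $\cY$ smooth and projective over $S$. By the localisation sequence and the surjectivity of $j$, the cycle $u$ is the pushforward of some $v\in\CH_{\dim X}(\cY\times_S\cY)$. Viewing $j$ as a map to $X$, we have
\[u=j_*\circ v\circ j^*,\qquad u^{N+1}=j_*\circ v\circ(\phi\circ v)^N\circ j^*,\qquad\text{where }\phi=j^*\circ j_*.\]
Replace $u$ by $u^3$ and $v$ by $v\circ j^*\circ u\circ j_*\circ v$. Then $v$ itself has zero realisation. It is homologically trivial on all closed fibres over $S$, hence numerically trivial on $Y\times Y$. Its codimension is at most $2\dim X_b+\dim S-\dim X$, which is at most $a_b$ by \eqref{eq delta}.

After the smooth base change $P\to B$, translation by the tautological section defines automorphisms of $X$ and $\cY$ commuting with $j$. The pullback of $\phi$ is therefore fixed by this translation. In other words, $\phi|_{Y\times Y}$ is invariant. By Proposition \ref{prop field}, a power of $\phi\circ v$ vanishes on the geometric generic fibre. As the coefficients are rational, it vanishes over a dense open subset of $S$. This proves (1).

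For (2), let $u$ have invertible realisation. The endomorphism algebra of a constructible complex is finite-dimensional, so the realisation is killed by some $F\in\Lambda[t]$ with $F(0)\neq0$. By (1), a power of $F$ kills $u$. Hence $u$ is invertible.\qed

\section{Motivic mirror symmetry over the elliptic locus in characteristic zero}\label{sec elliptic}

In this section $k=\CC$ and $D$ is a divisor of degree $2g$. A superscript $D$ indicates Higgs fields with values in $\cO_C(D)$, or in its pullback to $C'$. Let $B\subset\cA^D$ be the open subset where the spectral curve $\Sigma_b$ is integral. Let $q\colon B'\to B$ be the restriction of the finite map between Hitchin bases induced by $\pi_*$. For $b'\in B'$, the spectral curve $\Sigma'_{b'}$ over $C'$ maps birationally onto $\Sigma_{q(b')}$, and $G$ acts simply transitively on the non-empty fibres of $q$. By adjunction, the arithmetic genera of these two curves differ by
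\[\delta=n(n-r)g.\]

Let $\cN\subset\cM^D|_B$ and $\cN'\subset\cM'^D|_{B'}$ be defined by $\det E\simeq L$ and $\det\pi_*E'\simeq L'$, with no condition on the trace. Tensor product gives $\Gamma$-torsors
\begin{equation}\label{eq torsors}
\cN\times J\to\cM^D|_B,\qquad\cN'\times J\to\cM'^D|_{B'}.
\end{equation}
The targets are smooth, of dimensions $2gn^2+1$ and $2gnr+1$. So $\cN$ and $\cN'$ are smooth and $\dim\cN-\dim\cN'=2\delta$. Using Lemma \ref{lemma shift}, set
\[U=\fh(\cN/B)_\kappa,\qquad V=\fh(\cN'/B)_{\chi^{e-d},\kappa}\simeq\fh(\cN'/B)_{\chi^{-d},1}.\]

\begin{thm}\label{thm elliptic}
There is an isomorphism $U\simeq V\{-\delta\}$ in $\DM(B,\Lambda)$.
\end{thm}

\subsection{The cohomological input}

We use the following known facts.
\begin{itemize}
\item[(a)] The fibre $\cN_b$ has dimension $p_a(\Sigma_b)-g$. The identity component $P\to B$ of the relative Prym scheme is smooth and acts on $\cN$ with affine stabilisers \cite[\S4]{dC}. If $g_b$ is the geometric genus of $\Sigma_b$, then $a_b=g_b-g$, and the Severi inequality $\codim\overline{\{b\}}\geq p_a(\Sigma_b)-g_b$ holds \cite{CL,dC}. The corresponding statements hold for $\cN'\to B'$ \cite[\S2]{MS}.
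\item[(b)] The Betti realisations of $U$ and $V$ are sums of shifted simple perverse sheaves with support $q(B')$. For $U$ this is Ng\^o's support theorem; see \cite[\S3.2]{MS2}. By \eqref{eq torsors}, the realisation of $V$ is a summand of the direct image, under the finite map $q$, of the $\GL_r$-Hitchin complex on $B'$. That complex has full support \cite{Ngo,CL}.
\item[(c)] If $L'=L$, the Betti realisations of $U$ and $V\{-\delta\}$ are isomorphic after extending scalars to $\CC$ \cite[Theorem 0.2(a)]{MS2}. This holds for every $d$, because $\deg D$ is even and greater than $2g-2$.
\end{itemize}
The Higgs fields in \cite{MS,MS2} are trace-free; allowing a trace multiplies all spaces by $H^0(C,\cO(D))$. The characters attached there to the cover $\pi$ are the faithful characters of $G$ composed with $\rho$ \cite[\S1.4]{MS}, so they include $\kappa$.

By (a), Theorem \ref{thm nil} applies to $\cN\to B$. It also applies to $\cN'\to B$. Indeed, $P$ acts on $\cN'$ by pullback along $\Sigma'_{b'}\to\Sigma_b$. This pullback has affine kernel, so the stabilisers are affine. The two curves have the same normalisation and $q$ is finite, so \eqref{eq delta} is the Severi inequality on $B'$.

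\subsection{The generic fibre}

Let $B_1$ be a small smooth dense open subset of $q(B')$. Then $B_1'=q^{-1}(B_1)$ is a $G$-torsor over $B_1$, and $\Sigma'\to B_1'$ is smooth. The quotient $\widetilde\Sigma=\Sigma'/G\to B_1$ is the fibrewise normalisation of $\Sigma|_{B_1}$. For $N\in\Pic(C)$, let $F_N\subset\Pic(\widetilde\Sigma/B_1)$ be the scheme of line bundles with norm $N$. Put $N_1=L\otimes\cO(\binom n2D)$, and note that $\deg N_1\equiv d\bmod n$.

\begin{lemma}\label{lemma generic}
For every $L'$, we have $V|_{B_1}\simeq\fh(F_{N_1}/B_1)_\kappa$.
\end{lemma}
\begin{proof}
Since $F_{\cO}\times J\to\Pic^0(\widetilde\Sigma/B_1)$ is a $\Gamma$-torsor, the quotient $\bar A=F_\cO/\Gamma$ has connected fibres. It is an abelian scheme, and $F_N/\Gamma$ is a torsor under it. This torsor has finite order, so it admits a map to $\bar A$ which is \'etale locally multiplication by a positive integer. Such a map induces an isomorphism of motives \cite{DeMu}. Let $F'_N=F_N\times_{B_1}B_1'$, with $G$ acting on the second factor. Then
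\[\fh(F_N'/B_1)_{\chi^{-d},1}\simeq\fh(\bar A/B_1)\otimes\fh(B_1'/B_1)_{\chi^{-d}}\]
is independent of $N$.

The spectral correspondence identifies $\cN'|_{B_1}$ equivariantly with $F'_{N}$ for a suitable $N$. Moreover, the norm from $\Sigma'$ to $C'$ is an equivariant map $F'_{N_1}\to\Nm^{-1}(N_1)$. By Lemma \ref{lemma shift},
\[V|_{B_1}\simeq\fh(F'_{N_1}/B_1)_{\chi^{-d},1}\simeq\fh(F'_{N_1}/B_1)_{1,\kappa}=\fh(F_{N_1}/B_1)_\kappa.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{thm elliptic}}

We use the endoscopic correspondence of \cite{Yun,MS}. The line bundles on $\Sigma$ with norm $N_1$ form an open subset $\cN^{\mathrm{reg}}\subset\cN$. Pullback to the normalisation is a $\Gamma$-equivariant map $\nu\colon\cN^{\mathrm{reg}}|_{B_1}\to F_{N_1}$. On each fibre it is a torsor under the affine part of $P_b$, which has dimension $\delta$. By \eqref{eq corr}, the closure of the graph of $\nu$ defines a morphism $\fh(\cN/B)\to\fh(F_{N_1}/B)\{-\delta\}$ over an open subset of $B$ in which $B_1$ is closed.

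On the stalk at a general $b\in B_1$, the composite
\[H^*_c(\cN_b^{\mathrm{reg}})\to H^*(\cN_b)\to H^{*-2\delta}(F_{N_1,b})\]
is Poincar\'e dual to $\nu_b^*$. On each connected component, $\nu_b^*$ is the pullback from the abelian quotient of $P_b$ to $P_b$, which is injective. So the second arrow is surjective. Its $\kappa$-part is a map between spaces of equal dimension, by (c) and Lemma \ref{lemma generic} for $L'=L$. Hence its $\kappa$-part is bijective.

Compose with the isomorphism of Lemma \ref{lemma generic}, extend the resulting cycle to $B$, and apply the projectors defining $U$ and $V$. We obtain $\beta\colon U\to V\{-\delta\}$, whose realisation is an isomorphism over a dense open subset of $q(B')$. By (b), it is an isomorphism on all perverse cohomology sheaves, and so an isomorphism.

Replacing $\gamma$ by $-\gamma$ inverts $\chi$ and $\kappa$. Since $\dim\cN-\dim\cN'=2\delta$, the transpose of the morphism constructed for $-\gamma$ is a morphism $\beta'\colon V\{-\delta\}\to U$. Its realisation is an isomorphism by Verdier duality. By Theorem \ref{thm nil}(2), both $\beta'\beta$ and $\beta\beta'$ are invertible, so $\beta$ is an isomorphism.\qed

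\medskip
We now let the determinant vary. Map $\cM^D$ and $\cM'^D$ to $J$ by $\det E\otimes L^{-1}$ and $\det\pi_*E'\otimes L'^{-1}$.

\begin{cor}\label{cor GL}
Over $B\times J$, there is an isomorphism
\[\fh(\cM^D|_B/B\times J)_\kappa\simeq\fh(\cM'^D|_{B'}/B\times J)_{\chi^{e-d},\kappa}\{-\delta\}.\]
\end{cor}
\begin{proof}
By \eqref{eq torsors} and the K\"unneth formula, the two sides are the exterior products of $U$ and of $V\{-\delta\}$ with the same motive $([n]_*\one)_\kappa$ on $J$.
\end{proof}

\section{Specialisation and the BPS motive}\label{sec BPS}

In this section $k$ has any characteristic, and $O$ denotes either $k$ or a complete discrete valuation ring with residue field $k$.

\subsection{Specialisation of correspondences}\label{sec sp}

Let $T$ be an affine space over $O$, with generic point $\eta$, and let $0$ be the origin of $T_k$. Let $B$ be a quasi-projective $O$-scheme. By a \emph{family} we mean a quasi-projective $O$-scheme which is proper over $B\times T$ and smooth over $T$.

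Choose a chain $T=T_0\supset T_1\supset\dots\supset T_l=\{0\}$ of regular integral closed subschemes, each a divisor in the preceding one. For families $X$ and $Y$, specialisation along the resulting discrete valuation rings \cite[\S20.3]{Fulton} gives a map
\[\Sp\colon\CH(X_\eta\times_{B_\eta}Y_\eta)\to\CH(X_0\times_{B_k}Y_0).\]
It commutes with proper pushforward, flat pullback and refined intersection. Hence it preserves diagonals and composition, and sends isomorphisms between summands to isomorphisms between the specialised summands. Every cycle $u$ over $\eta$ extends over $T$, and $\Sp(u)$ is the Gysin pullback of any extension along $\{0\}\to T$. In particular, \emph{$\Sp$ does not depend on the chain}.

Suppose that a finite group acts on $B$, linearly on $T$, and compatibly on $X_\eta$. An element $w$ gives an isomorphism between the generic fibres of two families, namely $X$ and its twist by the automorphism $w$ of $B\times T$. Since $\Sp$ is independent of the chain, it commutes with such twists. The isomorphisms $\Sp(w)$ therefore make $\fh(X_0/B_k)$ an equivariant motive, and equivariant correspondences specialise to equivariant morphisms. The group need not act on $X$ itself.

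\subsection{Parabolic Higgs bundles}

Let $C$ be a smooth projective curve over $O$ with geometrically connected fibres. Let $S$ be a set of at least two disjoint sections, and put $D=K_C+S$. Let $\cP$ be the moduli space of $D$-twisted Higgs bundles of rank $n$ and degree $d$ with a complete flag at each $x\in S$, preserved by the residue. We impose stability for small generic parabolic weights. Thus semistability equals stability, and it implies semistability of the underlying Higgs bundle. By Yokogawa \cite{Yokogawa}, $\cP$ is quasi-projective over $O$ and proper over $\cA^D$. The ordered eigenvalues of the residues give a map
\[\cP\to T:=\Big\{\lambda\in(\AA^n)^S:\sum_{x,i}\lambda_{x,i}=0\Big\}.\]
The group $W=(\fS_n)^S$ acts on $T$.

We also need a variant. Let $S=S_0\sqcup I$. Suppose that the weights on $S_0$ alone are generic, and that those on $I$ are so small that stability does not depend on the flags at $I$. This can be arranged if $S_0\neq\emptyset$, or if $n$ and $d$ are coprime. Let $\cQ$ be the moduli space obtained by forgetting the flags at $I$, and let $\widetilde\cQ\to\cQ$ be obtained by adding frames of $E$ at $I$. The residues at $I$ and the eigenvalues at $S_0$ map $\widetilde\cQ$ to the hyperplane $H\subset\gl_n^I\times(\AA^n)^{S_0}$ of total trace zero.

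\begin{lemma}\label{lemma smooth}
The map $\widetilde\cQ\to H$ is smooth. In particular, taking $I=\emptyset$, the map $\cP\to T$ is smooth.
\end{lemma}
\begin{proof}
Let $\cE^+$ be the sheaf of endomorphisms of $E$ preserving the flags at $S_0$. Let $\cE^-\subset\cE^+$ consist of those which are nilpotent at $S_0$ and zero at $I$. In every characteristic, the trace pairing gives $\cE^-=(\cE^+)^\vee(-S)$.

The deformation complex of a point of $\widetilde\cQ$ is $[\cE^+(-I)\to\cE^+(D)]$. By Serre duality, its $\mathbb H^2$ is dual to the space of sections of $\cE^-$ commuting with $\theta$. This space is zero, since endomorphisms of stable objects are scalar. So $\widetilde\cQ$ is smooth over $O$.

The cokernel of the differential of $\widetilde\cQ\to\gl_n^I\times(\AA^n)^{S_0}$ is then the $\mathbb H^2$ of the subcomplex $[\cE^+(-I)\to\cE^-(D)]$. It is dual to the space of sections of $\cE^+$ commuting with $\theta$, so it has dimension one. The differential is therefore onto the tangent space of $H$.
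\end{proof}

Let $T^\circ\subset T$ be the open subset defined by two conditions: the eigenvalues at each point are distinct; and for $0<n'<n$, no sum formed by choosing $n'$ eigenvalues at each point is zero. Since $|S|\geq2$, this subset meets $T_k$ in every characteristic.

Under the second condition all spectral curves are geometrically integral. Indeed, the trace of a factor of the characteristic polynomial is a section of $K_C(S)$, and its residues sum to zero. So stability is automatic. Under the first condition, the flags are determined by the ordering of the eigenvalues. Thus $\cP|_{T^\circ}$ parametrises Higgs bundles together with an ordering of the eigenvalues of their residues. It is independent of the weights, and $W$ acts on it.

\subsection{The BPS motive}

Take $O=k$ and apply \S\ref{sec sp} with $B=\cM^D$. The group $W$ acts on $\fh(\cP_0/\cM^D)$.

\begin{defn}
The \emph{BPS motive} is $\cB=\fh(\cP_0/\cM^D)_{\sgn}\{|S|\binom n2\}$.
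\end{defn}

It is $\Gamma(k)$-equivariant. On $C'$ we use the marked points $\pi^{-1}(S)$, and write $\cP'$, $T'$, $W'$ and $\cB'$. The group $W'\rtimes G$ acts on $\cP'_\eta$, so $\cB'$ is $G\times\Gamma(k)$-equivariant.

To study $\cB$, return to a partition $S=S_0\sqcup I$ as above, and put $N=|I|\binom n2$. Let $\cQ_0\subset\cQ$ be the locus where the residues at $I$ and the eigenvalues at $S_0$ vanish. It is smooth by Lemma \ref{lemma smooth}. Its preimage $\cF\subset\cP_0$ is a bundle over $\cQ_0$ with fibre $\mathrm{Fl}^I$, where $\mathrm{Fl}$ is the variety of complete flags. The next lemma is a cycle-theoretic form of Springer theory; compare \cite[\S3]{MSY}.

\begin{lemma}\label{lemma Springer}
The correspondence $\alpha=[\cF]$ identifies $\fh(\cQ_0/\cQ)\{-N\}$ with the sign part of $\fh(\cP_0/\cQ)$ for the group $(\fS_n)^I$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma smooth}, after adding frames $\cP_0\to\cQ$ is a smooth pullback of the Springer map $T^*\mathrm{Fl}^I\to H$. So $\cF$ has codimension $N$, and its normal bundle is the relative cotangent bundle of $\cF\to\cQ_0$. Hence ${}^t\alpha\circ\alpha=(-1)^N(n!)^{|I|}$. It remains to prove that
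\begin{equation}\label{eq Springer}
\sum_{w\in(\fS_n)^I}\sgn(w)\Sp(w)=(-1)^N[\cF\times_{\cQ_0}\cF]=(-1)^N\alpha\circ{}^t\alpha.
\end{equation}

This is an identity between cycles of top dimension on $\cP_0\times_\cQ\cP_0$, so it can be checked after adding frames. It is then the smooth pullback of the same identity for the Grothendieck--Springer family $\widetilde{\gl}{}_n^I\times(\AA^n)^{S_0}\to(\AA^n)^S$. To see this, compute $\Sp$ for that family with a chain through $T$, at whose generic point the eigenvalues are distinct.

For the Grothendieck--Springer family in characteristic zero, the classes $\Sp(w)$ identify the group algebra with the algebra of top-dimensional cycles on the Steinberg variety \cite[Theorem 3.4.1]{CG}. The component $\mathrm{Fl}^I\times\mathrm{Fl}^I$ spans the two-sided ideal corresponding to the sign representation \cite[\S\S3.5--3.6]{CG}. It is thus a multiple of the sign projector, and its square, computed as above, determines the multiple. This gives the identity over $\QQ$. The family is smooth over $\ZZ$, so the identity specialises to characteristic $p$, again because $\Sp$ is independent of the chain.
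\end{proof}

The map $\cM\to\cM^D$ is a universal homeomorphism onto the locus of polystable Higgs bundles with zero residues. We identify motives on $\cM$ with motives supported on this locus.

\begin{prop}\label{prop BPS}
\begin{enumerate}
\item The motive $\cB$ is supported on $\cM$. Up to isomorphism, it is independent of the weights and of $S$.
\item If $n$ and $d$ are coprime, then $\cB\simeq\one$. If $r$ and $e$ are coprime, then $\cB'\simeq\one$. These isomorphisms are equivariant.
\item If $k=\CC$, the Betti realisation of $\cB$ is a shift of the BPS sheaf of \cite{KK}.
\end{enumerate}
\end{prop}
\begin{proof}
(1) For two systems of weights, the identity of $\cP_\eta$ specialises to a $W$-equivariant isomorphism. We may therefore apply Lemma \ref{lemma Springer} with $I=\{x\}$, for each $x\in S$ in turn. It shows that the residue at $x$ vanishes on the support of $\cB$.

Now let $S_0\subset S$ have at least two elements. Then $\cQ_0$ is the space $\cP_0$ formed with $S_0$. The flag bundle $\cF$ extends over the subspace of $T$ where the eigenvalues at $I$ vanish. Near the generic point of this subspace, $(\fS_n)^{S_0}$ acts on $\cP$ and preserves the extension of $\cF$. Using a chain through the subspace, we see that $\alpha$ commutes with $(\fS_n)^{S_0}$. So $\alpha$ identifies the BPS motives formed with $S_0$ and with $S$.

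(2) Apply Lemma \ref{lemma Springer} with $I=S$, so that $\cQ_0=\cM$, and likewise on $C'$. In this case $\Gamma(k)$ and $G$ act on the parabolic moduli spaces themselves and preserve $\cF$.

(3) Take $S$ large, and choose a section of $K_C(S)$ with non-zero residues $c_x$. It gives an extension $0\to\cO(-S)\to\cO\oplus K_C\to K_C(S)\to0$. By the critical locus description of \cite{KM,KK}, the BPS sheaf is a shift of the restriction to $\cM$ of the vanishing cycle sheaf $\varphi_f(\mathrm{IC}_{\cM^D})$, where $f$ pairs $\tr\theta^2$ with the class of this extension. Up to a scalar, $f=\sum_{x,i}c_x^{-1}\lambda_{x,i}^2$. As a quadratic form on $T$, its radical is the line $\lambda_{x,i}=tc_x$, on which $W$ acts trivially. The stalk of $\varphi_f(\Lambda_T)$ at $0$ is therefore one-dimensional, and $W$ acts on it by its determinant on $T$, which is $\sgn$.

Let $F$ be the realisation of $\fh(\cP/\cM^D\times T)$. It is locally acyclic over $T$, so it has no summand supported over a proper closed subset of $T$. By the decomposition theorem, $F$ is a shift of the intersection complex of the closure of $\cP|_{T^\circ}$ in $\cM^D\times T$. This closure is finite over $\cM^D$ and generically a $W$-torsor. So the $W$-invariant part of the direct image of $F$ is a shift of $\mathrm{IC}_{\cM^D}$. The $W$-structure on $F$ is determined over $T^\circ$. It is therefore induced by the closures of the graphs, and restricts over $0$ to the action defined by $\Sp$. By local acyclicity, $\varphi_fF\simeq F\otimes\varphi_f(\Lambda_T)$. Restricting over $0$ and taking $W$-invariants proves (3).
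\end{proof}

Part (3) justifies the name of $\cB$, and is not used below.

\section{From generic residues to the whole Hitchin base over $k$}\label{sec proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
The last assertion holds because $\kappa(\gamma)$ runs once through the characters of $\Gamma(k)$. Fix $\gamma$.

\emph{Step 1: lifting.} All constructions commute with extensions of algebraically closed fields, so we may assume that $k$ is countable. Let $O$ be the ring of Witt vectors of $k$ in positive characteristic, and $k[[t]]$ in characteristic zero. An algebraic closure of its fraction field $K$ is isomorphic to $\CC$. Lift $C$, the \'etale cover $\pi$, the line bundles $L,L'$ and a set $S=\{x_1,x_2\}$ of two points to $O$. Then $D=K_C+S$ has degree $2g$.

After a finite extension of $O$, which does not change $k$, we may assume that $\Gamma(O)=\Gamma(\CC)$. We may also assume that the isomorphism of Corollary \ref{cor GL} and its inverse are given by correspondences defined over $K$. The reduction map $\Gamma(O)\to\Gamma(k)$ is surjective, because $\Gamma$ is finite and flat. The homomorphism $\rho\colon\Gamma\to G$ is defined over $O$, so the character $\kappa$ of $\Gamma(O)$ is the pullback of the character $\kappa$ of $\Gamma(k)$. Hence the $\kappa$-projector over $K$ specialises to the $\kappa$-projector over $k$.

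\emph{Step 2: ordering the eigenvalues.} We apply \S\ref{sec sp} over the base $\mathbf B=\cA^D\times J$. Choose a section of $C'$ above each $x_i$, and one bijection $G\times\{1,\dots,r\}\simeq\{1,\dots,n\}$. These choices identify $T'$ with $T$ and embed $W'\rtimes G$ in $W=\fS_n\times\fS_n$. The group $G$ is embedded diagonally, so $\sgn$ is trivial on it. By Lemma \ref{lemma smooth}, $\cP$ and $\cP'$ are families over $\mathbf B\times T$.

Consider the closed subscheme of $\mathbf B_\eta$ where the residues have the eigenvalues prescribed by $\eta$. Since $\eta\in T^\circ$, it maps to the open subset $B\times J\subset\mathbf B_K$ of integral spectral curves, and it is a localisation of an \'etale $B\times J$-scheme. Pull back Corollary \ref{cor GL} to it. The resulting correspondences are $W$-equivariant, as they come from $B\times J$.

The pullback of $\cM^D$ is $\cP_\eta$. A point of the pullback of $\cM'^D$ distributes the $n$ eigenvalues at $x_i$ among the $m$ points above $x_i$. This pullback is therefore
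\[W\times^{W'}\cP'_\eta=(W\times G)\times^{W'\rtimes G}\cP'_\eta,\]
where $W'\rtimes G$ maps to $W\times G$ by the inclusion and the projection. It is the generic fibre of a family, namely the disjoint union of the twists of $\cP'$ by representatives of $W/W'$. The motive of the special fibre of this family is $\mathrm{Ind}_{W'\rtimes G}^{W\times G}\fh(\cP_0'/\mathbf B_k)$.

\emph{Step 3: specialising.} Applying $\Sp$, we obtain a $W$-equivariant isomorphism
\[\fh(\cP_0/\mathbf B_k)_\kappa\simeq\big(\mathrm{Ind}_{W'\rtimes G}^{W\times G}\fh(\cP_0'/\mathbf B_k)\big)_{\chi^{e-d},\kappa}\{-\delta\}.\]
The actions here are those used to define $\cB$ and $\cB'$. Indeed, we may use a chain with $T_1=T_k$, and the generic point of $T_k$ lies in $T^\circ$, over which the groups act by automorphisms. Take sign parts. By Frobenius reciprocity and the triviality of $\sgn$ on $G$,
\[\fh(\cP_0/\mathbf B_k)_{\sgn,\kappa}\simeq\fh(\cP'_0/\mathbf B_k)_{\sgn,\chi^{e-d},\kappa}\{-\delta\}.\]
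The two sign parts are the direct images of $\cB\{-n(n-1)\}$ and $\cB'\{-n(r-1)\}$, and
\[\delta+n(r-1)-n(n-1)=n(n-r)(g-1)=d_\gamma.\]

\emph{Step 4: fixing the determinant and the trace.} Restrict to $\cA_L\times\{0\}\subset\mathbf B_k$. By Proposition \ref{prop BPS}(1), the motives $\cB$ and $\cB'$ are supported on $\cM$ and $\cM'$. The preimages of $\cA_L\times\{0\}$ in these spaces are $\cM_L$ and $\cM_\pi$. Proper base change gives
\[(h_{L*}\cB)_\kappa\simeq(h_{\pi*}\cB')_{\chi^{e-d},\kappa}\{-d_\gamma\}.\]
By Lemma \ref{lemma shift}, the right-hand side is $(h_{\pi*}\cB')_{\chi^{-d},1}\{-d_\gamma\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main coprime}]
Take $L'=L$. By Proposition \ref{prop BPS}(2), both $\cB$ and $\cB'$ are equivariantly isomorphic to $\one$. By Lemmas \ref{lemma shift} and \ref{lemma fixed},
\[(h_{\pi*}\one)_{\chi^{-d},1}\simeq(h_{\pi*}\one)_{1,\kappa}\simeq(h_{\gamma*}\one)_\kappa.\]
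So Theorem \ref{main} gives the relative isomorphism. Summing over $\gamma$, pushing forward to $\Spec k$ and dualising gives \eqref{eq HPL}.
\end{proof}

\subsection{Consequences}

\begin{cor}[Motivic $\chi$-independence for $\SL_n$]\label{cor chi}
In every characteristic, the isomorphism class of $h_{L*}\cB\in\DM(\cA_L,\Lambda)$ depends on $L$ only through $\gcd(n,\deg L)$. In particular, $M(\cM_L)$ is the same for all $L$ of degree coprime to $n$.
\end{cor}
\begin{proof}
Fix $L'$ in Theorem \ref{main}. Two degrees having the same greatest common divisor with $n$ differ modulo $n$ by a factor $t\in(\ZZ/n\ZZ)^\times$. The permutation $\gamma\mapsto t\gamma$ of $\Gamma_\mu$ preserves the cover and replaces $\chi$ by $\chi^t$. So it matches the two sums of right-hand sides.
\end{proof}

\begin{ex}\label{ex rank two}
Let $n=2$ and let $d$ be odd. For $\gamma\neq0$, the space $\cM_\pi$ is the product of a vector space and a fibre of $\Nm\colon\Pic(C')\to\Pic(C)$. The quotient of the reduced fibre by $\Gamma(k)$ is a torsor under an abelian variety of dimension $g-1$, on which the Galois involution has linear part $-1$. The $\gamma$-sector realises to its odd cohomology, of dimension $2^{2g-3}$. The non-trivial characters of $\Gamma(k)$ therefore contribute
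\[(|\Gamma_\mu|-1)\,2^{2g-3}\]
to the dimension of the $\ell$-adic cohomology of $\cM_L$. If $2$ is invertible in $k$, then $|\Gamma_\mu|=2^{2g}$. In characteristic $2$ we have $|\Gamma_\mu|=2^f$, where $f\leq g$ is the $2$-rank of $C$. So both sides of the mirror symmetry isomorphism depend on the $2$-rank of the curve.
\end{ex}

\end{document}
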